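\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{expl}{Example}[section]
\newtheorem{rem}[expl]{Remark}
\numberwithin{equation}{section}
\def\i{\mathrm i}
\def\d{\mathrm d}
\def\R{\mathbb R}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cZ{\mathcal Z}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\eps{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\spec}{spec}
\let\Im\relax
\let\Re\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\title{Non-uniqueness for Kirchhoff equations below $H^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Kirchhoff equations are locally well-posed in $H^{3/2}\times H^{1/2}$. We prove that this exponent is sharp for uniqueness. For every smooth, non-constant and strictly hyperbolic nonlinearity there are data in $H^s\times H^{s-1}$ for all $s<3/2$ which admit a continuum of energy conserving solutions of the same regularity. For Kirchhoff's original equation such data are dense. In contrast, energy conserving solutions of Pokhozhaev's integrable equation are unique in the energy space. The construction rests on the splitting of a coefficient into a shape and a stabilising oscillation from [F. Hirosawa, J. Wirth, {\em $C^m$-theory of damped wave equations with stabilisation}].
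\end{abstract}

\maketitle

\section{The problem under consideration}
We study the Cauchy problem
\begin{equation}\label{K}
\ddot u+m(\sigma(t))Au=0,\qquad \sigma(t)=\|A^{1/2}u(t)\|^2,\qquad u(0)=u_0,\quad \dot u(0)=u_1,
\end{equation}
for a self-adjoint operator $A\ge0$ in a real Hilbert space $X$. Kirchhoff's equation is the case $A=-\Delta$, $m(\sigma)=1+\sigma$. The spectral resolution of $B=A^{1/2}$ turns \eqref{K} into the family of equations
\begin{equation}\label{mode}
\ddot v+m(\sigma(t))\xi^2v=0,\qquad \xi\in\spec B,
\end{equation}
coupled only through $\sigma$. We put $\cH^s=\dom B^s\times\dom B^{s-1}$, which is $H^s\times H^{s-1}$ for the Laplacian on $\R^d$. A {\em solution} is a function with $(u,\dot u)\in C([0,T];\cH^1)$ which satisfies \eqref{K} in the sense of distributions. Its energy is $\|\dot u\|^2+\int_0^\sigma m$. Data and solutions with bounded spectral support are called {\em band-limited}. For them \eqref{K} is an ordinary differential equation and the energy is constant.

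For smooth $m>0$ the problem is locally well-posed in $\cH^s$, $s\ge3/2$, by results of Arosio--Garavaldi \cite{AG} and Arosio--Panizzi \cite{AP}. This is the regularity which makes $\dot\sigma$ bounded. Ghisi and Gobbino asked whether uniqueness persists below it, see \cite[Open problems 4.3, 4.4]{GGu} and \cite[Open problem 6]{GGs}. The known examples of non-uniqueness, due to Arosio and Spagnolo \cite{AS}, need a non-Lipschitz $m$. Recent progress concerns existence. Solutions in $\cH^1$ were obtained for very lacunary data in \cite{GGgap}. Martinez \cite{Ma} constructed solutions in $\cH^{5/4}$ for data of small energy, as a first step towards well-posedness in that space. Campos, Killip and Vi\c{s}an \cite{CKV} point out that well-posedness of Kirchhoff's equation in $\cH^1$ is open. For Pokhozhaev's nonlinearity \cite{Po} they construct global $\cH^1$-solutions and leave their uniqueness open.

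We show that uniqueness fails in $\cH^s$ for every $s<3/2$ whenever $m$ is smooth, non-constant and bounded below by a positive constant. It fails even among strong limits of band-limited solutions. For Pokhozhaev's nonlinearity, which violates the lower bound or is singular, we prove uniqueness of energy conserving solutions.

The main tool is taken from the linear theory of Hirosawa \cite{Hi} and Hirosawa--Wirth \cite{HW}. In \cite{HW} a coefficient is split into a {\em shape} and an {\em oscillation}. For frequencies too low to follow the oscillation, only its primitives are estimated ({\em stabilisation}), and it is removed by an explicit change of the unknown. We make such a splitting of $m(\sigma(t))$ on each of infinitely many scales. The new point is that the shape seen on one scale records whether an instability has occurred on the next higher scale, and that this record triggers the same instability again.

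Several other ingredients have predecessors. Lacunary data were used for global existence in \cite{Man}, \cite{HiK}. Unstable simple modes are studied in \cite{CW}, \cite{GGm}, and energy transfer between modes in \cite{BGGH}, \cite{GGb}. Resonances accumulating at one instant go back to \cite{CDS} for linear equations. That errors may descend through infinitely many scales in finite time was proposed by Lorenz \cite{Lo}, and a lacunary cascade gives non-uniqueness for the Navier--Stokes equations in \cite{CP}.

Section~\ref{sec2} lists the assumptions and Section~\ref{sec3} checks them in examples. In Section~\ref{sec4} we construct and compare band-limited solutions. The two theorems are stated and proved in Section~\ref{sec5}. Three elementary computations are left to the appendix.

Dots denote derivatives in $t$ and primes derivatives in $\sigma$. We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$. The value of $C$, also in exponents, may differ between occurrences.

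\section{Assumptions}\label{sec2}
We use the functions
$$c=m^{1/2},\qquad h=1/c,\qquad \kappa=c'/(2c)$$
and require
\begin{description}
\item[(1)] $m\in C^\infty([0,\infty))$ and $m>0$;
\item[(2)] {\em non-degeneracy condition}: there is $\sigma_*>0$ with
$$m'(\sigma_*)\neq0\qquad\text{and}\qquad (hh'')'(\sigma_*)\ne0;$$
\item[(3)] {\em bounded gap condition}: there is $L>0$ such that every interval of length $L$ in $[0,\infty)$ meets $\spec B$.
\end{description}
We put $c_*=c(\sigma_*)$, $\kappa_*=\kappa(\sigma_*)$ and $\eps=\operatorname{sign}\kappa_*$.

The conditions play the following roles. By (3) we can choose a lacunary sequence of {\em levels}, each made of two nearby frequencies. One of them, the {\em pump}, carries almost all the energy of the level. The other, the {\em probe}, is extremely small. By the first part of (2) the pump drives the probe in parametric resonance. The probe then decays if its phase is exactly right, and grows otherwise. A probe which has grown lowers the variance of the oscillation that its level contributes to $\sigma$. By the second part of (2) this changes the strength of the resonance one level below, with a definite sign, so that the probe there grows as well. A change of the data at an arbitrarily high level thus reaches the lowest level within a fixed time.

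\section{Examples}\label{sec3}
\begin{expl}\label{ex1}
For $m(\sigma)=1+\sigma$ we have $hh''=\frac34(1+\sigma)^{-3}$. Hence (2) holds for every $\sigma_*>0$.
\end{expl}

\begin{expl}\label{ex2}
Every smooth non-constant $m$ with $\inf m>0$ satisfies (2). Indeed, $h$ is positive and bounded on $[0,\infty)$. If $hh''$ were a non-zero constant, then $h''$ would have a fixed sign and stay away from zero, which is impossible. If $hh''=0$, then $h$ is affine and therefore constant. So $(hh'')'\ne0$ on some interval, and $m'$ cannot vanish identically there. If $m$ is also real analytic, (2) holds for all $\sigma_*$ outside a discrete set.
\end{expl}

\begin{expl}
Pokhozhaev's nonlinearities are those with affine $h$. They violate (2) and are treated in Theorem~\ref{thm2}.
\end{expl}

\begin{expl}\label{ex4}
Condition (3) holds for $A=-\Delta$ on $\R^d$, on flat tori, and on any non-empty open subset of $\R^d$ with Dirichlet conditions. For a fixed cut-off function $\chi$, the function $f=\chi(x)e^{\i\xi x_1}$ satisfies $\|(A-\xi^2)f\|\lesssim(1+\xi)\|f\|$. Hence every $\xi\ge0$ has bounded distance from $\spec B$. In particular the string with fixed ends is covered.
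\end{expl}

\section{Construction of band-limited solutions}\label{sec4}
Assume (1)--(3). For large $n$ choose $\lambda_{n,1},\lambda_{n,2}\in\spec B$ with
$$|\lambda_{n,1}-e^{n!}|\le L,\qquad |\lambda_{n,2}-\lambda_{n,1}-\eps e^{2^n}|\le L,$$
and put
$$\lambda_n=\lambda_{n,1},\qquad \gamma_n=c_*|\lambda_{n,2}-\lambda_{n,1}|,\qquad E_n=\frac{2\gamma_n}{|\kappa_*|\lambda_n},\qquad T_n=\gamma_n^{-3/4}.$$
These are the frequency, the growth rate, the size and the time window of level $n$. For every fixed $C$ we have (Appendix, item 1)
\begin{equation}\label{scales}
\gamma_{n+1}\approx\gamma_n^2,\qquad (\log\lambda_{n+1})^C=o(\gamma_n),\qquad \gamma_{n+1}^C=o(\lambda_{n-1}),\qquad \lambda_n^C=o(\lambda_{n+1}).
\end{equation}
In particular $\gamma_{n-1}T_n\to0$. Let $e_{n,j}\in X$ be unit vectors whose spectral support with respect to $B$ lies within distance $\exp(-\lambda_n^2)$ of $\lambda_{n,j}$.

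Fix band-limited {\em background data} $(u_0^*,u_1^*)$ with $\|Bu_0^*\|^2=\sigma_*$. For integers $N>n_0$ and angles $\alpha=(\alpha_{n_0},\dots,\alpha_N)\in[0,\pi/2]^{N-n_0+1}$ let $u$ be the band-limited solution of \eqref{K} with
\begin{equation}\label{data}
(u_0,u_1)=(u_0^*,u_1^*)+\sum_{n=n_0}^N\sum_{j=1}^2\big(v_{n,j}(0)e_{n,j},\ \dot v_{n,j}(0)e_{n,j}\big),
\end{equation}
where the real numbers $v_{n,j}(0)$, $\dot v_{n,j}(0)$ are defined by
$$
c_*^{1/2}\lambda_{n,j}v_{n,j}(0)+\i c_*^{-1/2}\dot v_{n,j}(0)=
\begin{cases}\i E_n^{1/2},&j=1\quad\text{(pump)},\\ \i\lambda_{n+1}^{-2}e^{\i\eps\alpha_n},&j=2\quad\text{(probe)}.\end{cases}
$$
We work on $[0,T]$ with $T=T_{n_0}$, and $n_0$ is always taken sufficiently large. {\em In this section all constants are independent of $n_0,n,N,\alpha,t$, and $o(1)$ refers to $n_0\to\infty$, uniformly in $n\ge n_0$, $N$, $\alpha$ and $t$.}

The solution $u$ is the orthogonal sum of a background part and of the levels $n_0,\dots,N$. Let $u_{\le n}$ be the sum of the background and the levels up to $n$, and let $\sigma_n=\|Bu_{\le n}\|^2$ for $n\ge n_0-1$. Let $v_{n,j}(t)$ solve \eqref{mode} for $\xi=\lambda_{n,j}$ with the above initial values. As long as $\sigma\le\sigma_*+1$ we have (Appendix, item 2)
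\begin{equation}\label{scalar}
\sigma_n=\sigma_{n-1}+g_n+O(e^{-\lambda_n}),\qquad \dot\sigma_n=\dot\sigma_{n-1}+\dot g_n+O(e^{-\lambda_n}),\qquad g_n=\sum_j\lambda_{n,j}^2v_{n,j}^2 .
\end{equation}

\subsection{Diagonalisation -- Estimates for a single level}
We diagonalise level $n$ with the speed $c(\sigma_n)$, which ignores the higher levels. Put
$$a_{n,j}=c(\sigma_n)^{1/2}\lambda_{n,j}v_{n,j}+\i c(\sigma_n)^{-1/2}\dot v_{n,j},\qquad \cN_n=\sum_j|a_{n,j}|^2,\qquad \cZ_n=\sum_ja_{n,j}^2 .$$

\begin{lem}\label{lem1}
The solution exists on $[0,T]$. For $n_0-1\le n\le N$ it satisfies
\begin{equation}\label{apriori}
\sigma_n=\sigma_*+o(1),\qquad \sigma-\sigma_n\lesssim E_{n+1},\qquad \dot\sigma_n\lesssim\gamma_n,\qquad \ddot\sigma_n\lesssim\lambda_n\gamma_n .
\end{equation}
For $n_0\le n\le N$, $l=1,2$ and $\varphi\in C^1[0,T]$ we have
\begin{gather}
\cN_n=\cN_n(0)+O(\lambda_{n-1}^2E_n^2)=(1+o(1))E_n,\label{action}\\
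\int_0^t\varphi\,\cZ_n^l\,\d t\lesssim E_n^{l+1}\|\varphi\|_{C^1}.\label{osc}
\end{gather}
\end{lem}

\begin{proof}
It suffices to prove the estimates on any initial interval on which $\sigma\le\sigma_*+1$ and $\cN_n\le2E_n$ for all $n$, since they improve these two bounds. On such an interval the background moves by $O(T)=o(1)$. Summing over the levels and using $\lambda_kE_k\approx\gamma_k$ and
\begin{equation}\label{sdd}
\dot\sigma_n=2\langle Au_{\le n},\dot u_{\le n}\rangle,\qquad \ddot\sigma_n=2\|B\dot u_{\le n}\|^2-2m(\sigma)\|Au_{\le n}\|^2,
\end{equation}
we obtain \eqref{apriori}. As $m(\sigma)-m(\sigma_n)=O(E_{n+1})$, differentiation gives
\begin{gather}
\dot a_{n,j}=-\i\lambda_{n,j}c(\sigma_n)a_{n,j}+q_n\overline{a_{n,j}}+O(\lambda_nE_{n+1}|a_{n,j}|),\label{aeq}\\
q_n=\kappa(\sigma_n)\dot\sigma_n=\kappa(\sigma_n)\Big(\dot\sigma_{n-1}+\sum_j\lambda_{n,j}\Im a_{n,j}^2\Big)+O(e^{-\lambda_n}).\label{qeq}
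\end{gather}
Consequently
$$\frac{\d}{\d t}\cZ_n^l=-2\i l\lambda_nc(\sigma_n)\cZ_n^l+O(\gamma_nE_n^l).$$
We solve this for $\cZ_n^l$ and integrate by parts. Since $\|\varphi/c(\sigma_n)\|_{C^1}\lesssim\gamma_n\|\varphi\|_{C^1}$ and $\gamma_n/\lambda_n\approx E_n$, this proves \eqref{osc}. Next,
$$\dot\cN_n=2q_n\Re\cZ_n+O(\lambda_nE_{n+1}E_n)=2\kappa(\sigma_n)\dot\sigma_{n-1}\Re\cZ_n+\kappa(\sigma_n)\lambda_n\Im\cZ_n^2+O(\gamma_nE_n^2).$$
The two coefficients have $C^1$-norms $O(\lambda_{n-1}^2)$ and $O(\lambda_n\gamma_n)$. So \eqref{osc} and \eqref{scales} give \eqref{action}.
\end{proof}

\subsection{The resonance inside a level}
The functions $a_{n,j}$ never vanish. Let $\theta_{n,j}$ be continuous arguments of them, chosen such that $\omega_n=\eps(\theta_{n,2}-\theta_{n,1})$ satisfies $\omega_n(0)=\alpha_n+o(1)$. We define
$$\hat\omega_n=\omega_n+\frac{\gamma_n}{4c_*\lambda_n}\big(\sin(2\theta_{n,1}+2\theta_{n,2})-\sin4\theta_{n,1}\big)=\omega_n+o(1).$$
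The {\em exit time} $t_n$ is the first $t\in[0,T]$ with $|\hat\omega_n(t)-\pi/4|\ge\pi/8$, and $t_n=T$ if there is none. The growth of the probe is measured by
$$w_n=\Im(\overline{a_{n,1}}a_{n,2})=\lambda_{n,1}v_{n,1}\dot v_{n,2}-\lambda_{n,2}v_{n,2}\dot v_{n,1},\qquad \Phi_n=\frac{\gamma_n^3}{E_n^2}\int_0^{T_n}w_n^2\,\d t .$$
We call level $n$ {\em active} if $\Phi_n\ge1$. Note that $w_n=O(E_n)$ and
\begin{equation}\label{wdot}
\dot w_n=(\lambda_{n,1}-\lambda_{n,2})\big(\dot v_{n,1}\dot v_{n,2}+m(\sigma)\lambda_{n,1}\lambda_{n,2}v_{n,1}v_{n,2}\big)=O(\gamma_nE_n).
\end{equation}

\begin{lem}\label{lem2}
\begin{itemize}
\item[(a)] On $[0,t_n]$ we have $|a_{n,2}|\lesssim\lambda_{n+1}^{-2}$. In particular $\Phi_n\le1/2$ if $t_n=T$.
\item[(b)] If $t_n\le T_n/4$, then level $n$ is active.
\item[(c)] For every $N$ there is a choice $\alpha^N$ of the angles with $t_n=T$ for all $n_0\le n\le N$.
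\end{itemize}
\end{lem}

\begin{proof}
We omit the index $n$ on $a,\theta,\omega,q,w,\lambda,\gamma,E$. By \eqref{aeq},
$$\dot\theta_j=-\lambda_{n,j}c(\sigma_n)-q\sin2\theta_j+o(1),\qquad \frac{\d}{\d t}\log|a_2|=q\cos2\theta_2+o(1).$$
Whenever $|a_2|^2\le E/\gamma$, \eqref{action} and \eqref{qeq} give $q=2\eps\gamma\sin2\theta_1+o(\gamma)$, and therefore
\begin{align*}
\dot\omega&=-\gamma\cos2\omega+\gamma\cos(2\theta_1+2\theta_2)-\gamma\cos4\theta_1+o(\gamma),\\
\tfrac{\d}{\d t}\log|a_2|&=-\gamma\sin2\omega+\eps\gamma\sin(2\theta_1+2\theta_2)+o(\gamma).
\end{align*}
Put $\ell=\log|a_2|-\eps\gamma(4c_*\lambda)^{-1}\cos(2\theta_1+2\theta_2)$. Since $\dot\theta_j=-(1+o(1))c_*\lambda$, we obtain
\begin{equation}\label{polar}
\dot{\hat\omega}=-\gamma(\cos2\hat\omega+o(1)),\qquad \dot\ell=-\gamma(\sin2\hat\omega+o(1))\qquad\text{whenever }|a_2|^2\le E/\gamma .
\end{equation}

(a) Before $t_n$ we have $\sin2\hat\omega\ge2^{-1/2}$. So $\ell$ decreases, and the restriction in \eqref{polar} remains satisfied. If $t_n=T$, it follows that $w^2\lesssim E\lambda_{n+1}^{-4}$ and $\Phi_n=o(1)$.

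(b) We argue on the maximal initial subinterval of $[0,\frac9{10}T_n]$ on which $|a_2|^2\le E/\gamma$. At time $t_n$ the angle $\hat\omega$ lies in $[-\frac\pi8,\frac\pi8]$ or in $[\frac{3\pi}8,\frac{5\pi}8]$. By \eqref{polar} it enters
$$\mathcal U=[-\tfrac{3\pi}8,-\tfrac\pi8]\cup[\tfrac{5\pi}8,\tfrac{7\pi}8]$$
within a further time $O(1/\gamma)$ and does not leave it again. Up to the entry we have $|a_2|\lesssim\lambda_{n+1}^{-2}$ and $\dot\ell\ge-(1+o(1))\gamma$. Afterwards $\dot\ell\ge\gamma/2$. If the subinterval were all of $[0,\frac9{10}T_n]$, we would get
$$\ell(\tfrac9{10}T_n)\ge-2\log\lambda_{n+1}+\big(\tfrac{13}{40}-\tfrac14-o(1)\big)\gamma^{1/4}>1$$
by \eqref{scales}, a contradiction. Hence there is a time before $\frac9{10}T_n$ at which $|a_2|^2=E/\gamma$ and $\hat\omega\in\mathcal U$. At that time $w^2=|a_1|^2|a_2|^2\sin^2\omega\approx E^2/\gamma$. By \eqref{wdot} this persists for a time $\approx\gamma^{-3/2}$. Thus $\Phi_n\gtrsim\gamma^{1/2}$.

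(c) We use a shooting argument of Wa\.zewski type. By (a) and \eqref{polar}, if $|\hat\omega_n(t_n)-\pi/4|=\pi/8$, then $\hat\omega_n$ crosses this boundary outwards with non-zero speed. Hence $t_n$ and $F_n(\alpha)=\hat\omega_n(t_n)-\pi/4$ are continuous in $\alpha$. On the faces $\alpha_n=0$ and $\alpha_n=\pi/2$ of the cube we have $t_n=0$, with $F_n<0$ and $F_n>0$ respectively. The Poincar\'e--Miranda theorem gives a common zero of all $F_n$, and $F_n=0$ excludes an exit.
\end{proof}

\subsection{Stabilisation -- The shape of the coefficient}
Now fix $n_0\le n<N$ and write
$$\lambda=\lambda_n,\qquad\gamma=\gamma_n,\qquad E=E_n,\qquad \eta=E_{n+1},\qquad \nu=\lambda^{-1/3}\eta^2,\qquad W=\tfrac12w_{n+1}^2 .$$
We call a quantity {\em negligible} if it is $O(\lambda^C\eta^3)$, and write $f_1\equiv f_2$ if $f_1-f_2$ is negligible. Negligible quantities are $o(\nu)$. The shape of $m(\sigma)$, as seen from the levels up to $n$, is described by the function
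\begin{equation}\label{M}
M(\sigma,J,V)=m(\sigma)+c'(\sigma)J-(ch')'(\sigma)V .
\end{equation}

\begin{lem}\label{lem3}
There are functions $J,V,\varrho\in C^2[0,T]$ with the following properties.
\begin{itemize}
\item[(a)] $J(0)=O(\eta)$ and $V(0)=O(\eta^2)$, and these values do not depend on $\alpha_k$, $k>n$. The first and second derivatives of $J$ and $V$ are $O(\gamma_{n+1}^2\eta^2)$.
\item[(b)] $V-V(0)\equiv-W$ and $J-J(0)=-h'(\sigma_{n-1})W+O\big(\gamma_{n-1}\int_0^tW\d t+\nu\big)$.
\item[(c)] $m(\sigma)=M(\sigma_n,J,V)+\ddot\varrho$, where $\varrho(0)=\dot\varrho(0)=0$, $\dot\varrho=O(\eta^2)$ and $\varrho$ is negligible.
\end{itemize}
\end{lem}

\begin{proof}
Here $v_j,g,w,\cN,\cZ$ belong to level $n+1$. The functions $m,c,h$ and their derivatives are evaluated at $\sigma_n(t)$ unless an argument is shown.

{\sl Part 1.} Let $z$ be the expression \eqref{wdot} for $\dot w$ with $m(\sigma)$ replaced by $m(\sigma_{n+1})$. Then $z\equiv\dot w$, $z=O(\gamma_{n+1}\eta)$ and
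$$\dot z=-(\lambda_{n+1,1}-\lambda_{n+1,2})^2m(\sigma_{n+1})w+O(\gamma_{n+1}^2\eta)=O(\gamma_{n+1}^2\eta).$$
With $I_0=c_*\eta\,h(\sigma_n(0))$ we define
$$V=\frac38I_0^2-\int_0^twz\,\d t,\qquad J=I_0+h'(\sigma_n(0))V(0)+\int_0^th'\dot V\,\d t .$$
This gives (a). As $w(0)\equiv0$, it also gives the first half of (b). For the second half we replace $h'(\sigma_n)$ by $h'(\sigma_{n-1})$ in the last integral, which costs $O(E\gamma_{n+1}^2\eta^2)=O(\nu)$, and integrate by parts.

{\sl Part 2.} Let $\rho=\frac12\sum_jv_j^2$. Then $\rho\equiv0$, $\dot\rho=O(\eta^2)$ and $\dot\rho(0)\equiv0$. Let $\varphi$ be of the form $F(\sigma_n)$ or $F(\sigma_n)\dot\sigma_n$ with a fixed smooth $F$. We claim that
\begin{equation}\label{rules}
\int_0^t\varphi\dot\rho\,\d t\equiv0,\qquad \int_0^t\varphi\ddot\rho\,\d t\equiv\varphi\dot\rho,\qquad \int_0^t\varphi\,(c^2g^2-V)\,\d t\equiv0 .
\end{equation}
The first relation follows by parts, and it holds for every function of $C^1$-norm $O(\lambda^C)$. Replacing $m(\sigma)$ by $m(\sigma_n)$ in \eqref{sdd} shows that $\dot\varphi$ is such a function up to an error $O(\lambda^C\eta)$. So $\int_0^t\dot\varphi\dot\rho\,\d t\equiv0$, which gives the second relation. For the third we use $c(\sigma_{n+1})g=\frac12(\cN+\Re\cZ)$ and $|\cZ|^2=\cN^2-4w^2$. By \eqref{action} we have $\cN=I_0+O(\lambda^2\eta^2)$, and hence
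$$c^2g^2\equiv\tfrac38\cN^2-\tfrac12w^2+\tfrac12\cN\Re\cZ+\tfrac18\Re\cZ^2\equiv V+\tfrac12I_0\Re\cZ+\tfrac18\Re\cZ^2 .$$
Now \eqref{osc} applies.

{\sl Part 3.} Put
$$f=m(\sigma_n+g)-m(\sigma_n),\qquad D=\sum_j\dot v_j^2+\int_{\sigma_n}^{\sigma_n+g}m(\varsigma)\,\d\varsigma,\qquad I=hD .$$
Then $m(\sigma)=m+f+O(E_{n+2})$ and $I(0)\equiv I_0$. Equation \eqref{mode} and Taylor's formula in $g=O(\eta)$ yield
$$\dot D\equiv f\dot\sigma_n,\qquad \ddot\rho=\sum_j\dot v_j^2-m(\sigma)g\equiv D-2mg-\tfrac32m'g^2 .$$
We use the second relation to eliminate the linear term from $f\equiv m'g+\frac12m''g^2$. Since $m'/(2m)=c'h$ and $\frac12m''-\frac34m'^2/m=-c^3h''$, this gives
\begin{equation}\label{f}
f\equiv c'I-c'h\ddot\rho-c^3h''g^2 .
\end{equation}
With $(ch)'=0$ it follows that
$$\dot I\equiv\dot\sigma_n(h'cI+hf)\equiv\dot\sigma_n(h'\ddot\rho-h''c^2g^2).$$
By \eqref{rules} and the definition of $J$,
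$$I\equiv I_0+h'\dot\sigma_n\dot\rho-\int_0^th''\dot\sigma_nV\,\d t=J-h'V+h'\dot\sigma_n\dot\rho .$$
Inserting this into \eqref{f} we arrive at
$$m(\sigma)-M(\sigma_n,J,V)\equiv c'h'\dot\sigma_n\dot\rho-c'h\ddot\rho-ch''(c^2g^2-V).$$
Let $\varrho$ be the second primitive of the left-hand side with zero initial values. Then \eqref{rules} gives first $\dot\varrho\equiv-c'h\dot\rho$ and then $\varrho\equiv0$.
\end{proof}

\subsection{Transfer to the next lower level}
We keep the notation of the previous subsection.

\begin{lem}\label{lem4}
Let $u^{\rm I}$ and $u^{\rm II}$ be two solutions with data \eqref{data} whose angles $\alpha_k$ agree for $k\le n$. Assume that $t_n=t_{n+1}=T$ for $u^{\rm I}$ and that level $n+1$ is active for $u^{\rm II}$. Then level $n$ is active for $u^{\rm II}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem2}(b) it suffices to exclude that $t_n>T_n/4$ for $u^{\rm II}$. Suppose that this is the case. Then both solutions satisfy
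\begin{equation}\label{cone}
|a_{n,2}|\lesssim\lambda_{n+1}^{-2},\qquad |\omega_n-\pi/4|\le\pi/8+o(1)\qquad\text{on }[0,T_n/4].
\end{equation}
Parts 1 and 2 apply to either solution on this interval.

{\sl Part 1. Removing the oscillation.} For a solution $v$ of \eqref{mode} with $0\le\xi\le2\lambda$ put
$$x=\xi(1+\xi^2\varrho)v,\qquad y=(1-\xi^2\varrho)\dot v+\xi^2\dot\varrho v .$$
The pair $(x,y)$ differs from $(\xi v,\dot v)$ by a relative error $o(1)$, and is equal to it at $t=0$. By Lemma~\ref{lem3}(c), with $M=M(\sigma_n,J,V)$,
$$\dot x=\xi y+2\xi^3\varrho\dot v,\qquad \dot y=-\xi Mx+\xi^4\varrho\,(M+m(\sigma))v .$$
We apply this transformation to $v_{n,j}$, obtaining $(x_j,y_j)$. We also apply it, with $B$ in place of $\xi$, to $u_{\le n-1}$, obtaining $(\bx,\by)$. Put
$$p=\|\bx\|^2,\qquad p_1=2\langle B\bx,\by\rangle=O(\gamma_{n-1}),\qquad \tilde\sigma=p+x_1^2 .$$
By \eqref{scalar} and \eqref{cone} we have $\tilde\sigma\equiv\sigma_n$. From now on $M$ without arguments means $M(\tilde\sigma,J,V)$. Then all the transformed pairs satisfy
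\begin{equation}\label{xy}
\dot x=\xi y+O(\lambda^C\eta^3|(x,y)|),\qquad \dot y=-\xi Mx+O(\lambda^C\eta^3|(x,y)|).
\end{equation}
Thus the probe no longer enters the coefficient. For the vector $\Pi=(p,p_1,J,V,\dot J,\dot V)$ we get
\begin{equation}\label{Pi}
\dot\Pi\equiv\big(p_1,\ 2\|B\by\|^2-2M\|B\bx\|^2,\ \dot J,\ \dot V,\ \ddot J,\ \ddot V\big).
\end{equation}

{\sl Part 2. Diagonalising the shape.} Let $b_j=M^{1/4}x_j+\i M^{-1/4}y_j=(1+o(1))a_{n,j}$ and write
$$b_1=(Er)^{1/2}e^{\i\theta},\qquad \arg b_2=\theta+\eps\psi,$$
where $\theta(0)=\pi/2$, $r=1+o(1)$ and $\psi=\omega_n+o(1)$. With $Q=\dot M/(4M)$, \eqref{xy} gives
\begin{gather*}
\dot\theta\equiv-\lambda M^{1/2}-Q\sin2\theta,\qquad \dot r\equiv2rQ\cos2\theta,\\
\dot\psi\equiv-\frac\gamma{c_*}M^{1/2}-\eps Q\big(\sin(2\theta+2\eps\psi)-\sin2\theta\big),\\
4MQ\equiv M_\sigma\,(p_1+\lambda Er\sin2\theta)+M_J\dot J+M_V\dot V .
\end{gather*}

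Let $\Lambda$ stand for any power $\lambda_{n-1}^C$, so that $\lambda^{-1}\Lambda\eta^2=o(\nu)$. Let $S$ stand for any scalar or vector function of $(\Pi,r,\psi,\theta)$ with three properties. It is the same function for both solutions. It is $2\pi$-periodic in $\theta$. Its derivatives of each fixed order $\ge0$ are $O(\Lambda)$ on the convex set
$$|p-\sigma_*|+|J|+|V|\le\sigma_*/2,\qquad |J|+|V|\le E,\qquad |p_1|+|\dot J|+|\dot V|\le\gamma,\qquad |r-1|\le1/2 .$$
Both solutions stay in this set. The implicit function theorem, applied to $\tilde\sigma=p+ErM(\tilde\sigma,J,V)^{-1/2}\cos^2\theta$, gives $\tilde\sigma=p+\lambda^{-1}S$. Therefore
$$QM^{-1/2}\equiv G_0+\lambda ErG\sin2\theta+\lambda^{-1}S,\qquad G=\frac{M_\sigma}{4M^{3/2}}(p,J,V),$$
where $G_0$ is of type $S$ and depends only on $\Pi$.

We take the phase of the pump as the new time, $\tau=(\pi/2-\theta)/\lambda$. Then $\cT=\d t/\d\tau$ satisfies
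\begin{equation}\label{T}
\cT\equiv M(p,J,V)^{-1/2}+\lambda^{-1}S,\qquad \cT M\equiv M(p,J,V)^{1/2}+\lambda^{-1}S .
\end{equation}
In particular $\cT=1/c_*+o(1)$, so both solutions are defined for $0\le\tau\le\tau_*:=c_*T_n/5$. Moreover,
\begin{align*}
\frac{\d r}{\d\tau}&\equiv2r(G_0+\lambda ErG\sin2\theta)\cos2\theta+\lambda^{-1}S,\\
\frac{\d\psi}{\d\tau}&\equiv-\frac\gamma{c_*}-\eps(G_0+\lambda ErG\sin2\theta)\big(\sin(2\theta+2\eps\psi)-\sin2\theta\big)+\lambda^{-1}S .
\end{align*}
The explicit terms have the $\theta$-averages $0$ and $-\gamma/c_*+\eps\lambda ErG\sin^2\psi$. Let $S_1,S_2$ be the mean-free $\theta$-primitives of their mean-free parts, and put $\hat r=r+\lambda^{-1}S_1$ and $\hat\psi=\psi+\lambda^{-1}S_2$. As $\d\theta/\d\tau=-\lambda$, we obtain
\begin{align}
\frac{\d\hat r}{\d\tau}&\equiv\lambda^{-1}\Big(S+S\cdot\frac{\d\Pi}{\d\tau}\Big),\label{rhat}\\
\frac{\d\hat\psi}{\d\tau}&\equiv-\frac\gamma{c_*}+\eps\lambda ErG\sin^2\psi+\lambda^{-1}\Big(S+S\cdot\frac{\d\Pi}{\d\tau}\Big).\label{psihat}
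\end{align}
Here $\d\Pi/\d\tau=O(\Lambda)$ by \eqref{Pi}. The function $S_1$ and the functions $S$ in \eqref{T} and \eqref{rhat} do not depend on $\psi$.

{\sl Part 3. Comparing the coefficients.} Let $\delta$ denote the value for $u^{\rm II}$ minus the value for $u^{\rm I}$ at the same $\tau\in[0,\tau_*]$. Then $\delta\theta=0$. By Lemma~\ref{lem3}(a) the differences of $\bx,\by,J,V,r,\psi$ vanish at $\tau=0$. For $u^{\rm I}$ the function $W$ is negligible by Lemma~\ref{lem2}(a). From now on $W$ belongs to $u^{\rm II}$ and is regarded as a function of $\tau$, and $\cW=\int_0^\tau W\d\tau$. Lemma~\ref{lem3}(b) gives
\begin{equation}\label{dJV}
\delta V\equiv-W,\qquad \delta J=-(h'(\sigma_*)+o(1))W+O(\gamma_{n-1}\cW+\nu).
\end{equation}
Both are $O(\eta^2)$, because $0\le W\lesssim\eta^2$ and $\gamma_{n-1}\tau_*=o(1)$.

Put $\Xi=|\delta\cT|+|\delta(\cT M)|+\nu$ and $\Xi^*=\sup_{[0,\tau_*]}\Xi$. For the component $(\bx_k,\by_k)$ of $(\bx,\by)$ in a level $k<n$ consider
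$$d_k=\big(m(p^{\rm I})\|\delta\bx_k\|^2+\|\delta\by_k\|^2\big)^{1/2}.$$
By \eqref{xy},
$$\frac{\d}{\d\tau}\delta\bx_k\equiv\cT^{\rm I}B\,\delta\by_k+\delta\cT\,B\by_k^{\rm II},\qquad \frac{\d}{\d\tau}\delta\by_k\equiv-\cT^{\rm I}M^{\rm I}B\,\delta\bx_k-\delta(\cT M)\,B\bx_k^{\rm II}.$$
Since $\d p^{\rm I}/\d\tau=O(\gamma_{n-1})$ and $\lambda_k|M^{\rm I}-m(p^{\rm I})|\lesssim\lambda_kE\lesssim1$, it follows that
$$\frac{\d}{\d\tau}d_k^2\lesssim\gamma_{n-1}d_k^2+\lambda_kE_k^{1/2}\,\Xi\,d_k,\qquad\text{hence}\qquad d_k\lesssim\lambda_kE_k^{1/2}\int_0^\tau\Xi\,\d\tau .$$
The same holds for the background with $1$ in place of $\lambda_k$ and $E_k$. Summing over the components, and using \eqref{Pi} and Lemma~\ref{lem3}(a), we get
\begin{equation}\label{dp}
\delta p\lesssim\gamma_{n-1}\int_0^\tau\Xi\,\d\tau,\qquad |\delta\Pi|+\Big|\delta\frac{\d\Pi}{\d\tau}\Big|\lesssim\Lambda(\Xi^*+\eta^2).
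\end{equation}
Integration of \eqref{rhat} now gives $\sup|\delta r|\lesssim\lambda^{-1}\Lambda(\sup|\delta r|+\Xi^*+\eta^2)$, and the first term on the right can be absorbed. By \eqref{T},
\begin{equation}\label{Xi}
\Xi\lesssim|\delta p|+|\delta J|+|\delta V|+\lambda^{-1}\Lambda(\Xi^*+\eta^2)+\nu .
\end{equation}
Together with \eqref{dp} this shows $\Xi^*\le o(1)\Xi^*+C\eta^2$. Hence $\Xi^*\lesssim\eta^2$ and
\begin{equation}\label{crude}
|\delta\Pi|+\Big|\delta\frac{\d\Pi}{\d\tau}\Big|\lesssim\Lambda\eta^2,\qquad \delta r\lesssim\nu .
\end{equation}
Now \eqref{Xi} reads $\Xi\lesssim|\delta p|+W+\gamma_{n-1}\cW+\nu$. So \eqref{dp} and Gronwall's inequality give $\delta p\lesssim\gamma_{n-1}\cW+\nu$. With \eqref{dJV} and the mean value theorem we conclude that
\begin{equation}\label{dG}
\delta G=(\Gamma+o(1))W+O(\gamma_{n-1}\cW+\nu),\qquad \Gamma=-(h'G_J+G_V)(\sigma_*,0,0).
\end{equation}
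Item 3 of the appendix shows that $\Gamma=\frac14h\,(hh'')'$ at $\sigma_*$. Thus $\Gamma\ne0$ by assumption (2).

{\sl Part 4. Comparing the probes.} Let $\zeta=\delta\hat\psi$. By \eqref{crude} we have $\zeta=(1+o(1))\delta\psi+O(\nu)$. So $\zeta(0)=O(\nu)$, and $|\zeta|\le1$ by \eqref{cone}. Next, $\eps\lambda ErG=(2+o(1))\gamma/c_*$, and between $\psi^{\rm I}$ and $\psi^{\rm II}$ the derivative of $\sin^2$ lies in $[2^{-1/2}-o(1),1]$. Hence \eqref{psihat}, \eqref{crude} and \eqref{dG} give
$$\frac{\d\zeta}{\d\tau}=\beta\zeta+\eps\Gamma\beta_1W+O(\gamma\gamma_{n-1}\cW+\gamma\nu)$$
with measurable functions $\gamma/c_*\le\beta\le3\gamma/c_*$ and $0<\beta_1\approx\gamma$. Put
$$\mathcal B(\tau)=\int_0^\tau\beta\,\d\tau,\qquad Y=\int_0^{\tau_*}e^{-\mathcal B}W\d\tau .$$
Since $W\ge0$, Fubini's theorem gives $\int_0^{\tau_*}e^{-\mathcal B}\cW\,\d\tau\lesssim Y/\gamma$. Variation of constants therefore yields
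$$e^{-\mathcal B(\tau_*)}|\zeta(\tau_*)|\ge C^{-1}\gamma Y-C\gamma_{n-1}Y-C\nu .$$
Level $n+1$ of $u^{\rm II}$ is active and $\gamma T_{n+1}=o(1)$. So $Y\gtrsim\gamma_{n+1}^{-3}\eta^2$, and in particular $\nu=o(Y)$. The first term on the right dominates, and we obtain
$$|\zeta(\tau_*)|\gtrsim\lambda_{n+1}^{-3}\exp(\gamma^{1/4}/5).$$
By \eqref{scales} this contradicts $|\zeta|\le1$.
\end{proof}

\begin{cor}\label{cor5}
If the last angle of $\alpha^N$ is replaced by $0$, then all levels $n_0,\dots,N$ are active.
\end{cor}
\begin{proof}
We have $t_N=0$, so level $N$ is active by Lemma~\ref{lem2}(b). Now apply Lemma~\ref{lem4} for $n=N-1,\dots,n_0$, taking for $u^{\rm I}$ the solution with angles $\alpha^N$.
\end{proof}

\section{Main results -- Non-uniqueness and uniqueness}\label{sec5}
The first result follows by letting $N\to\infty$. The change of the last angle disappears from the data, but its effect on each fixed level remains.

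\begin{thm}\label{thm1}
Assume (1)--(3). Let $(u_0^*,u_1^*)$ be band-limited with $\|A^{1/2}u_0^*\|^2=\sigma_*$, and let $1\le s_0<3/2$. Then every $\cH^{s_0}$-neighbourhood of $(u_0^*,u_1^*)$ contains data
$$(u_0,u_1)\in\bigcap_{1\le s<3/2}\cH^s$$
for which \eqref{K} has a continuum of different solutions on some interval $[0,T]$. Each of them is a limit of band-limited solutions in $C([0,T];\cH^s)$ for all $1\le s<3/2$, and so conserves the energy. Two of them differ on every interval $[0,T']$, $0<T'\le T$.
\end{thm}

\begin{proof}
Fix a large $n_0$. For each $N>n_0$ we keep the angles $\alpha_n^N$, $n<N$, from Lemma~\ref{lem2}(c) and choose the last angle in one of the following ways.
\begin{itemize}
\item[(i)] $\alpha_N=\alpha_N^N$. Then $\Phi_n\le1/2$ for all $n$ by Lemma~\ref{lem2}(a).
\item[(ii)] $\alpha_N=0$. Then $\Phi_n\ge1$ for all $n$ by Corollary~\ref{cor5}.
\item[(iii)] For a given $\vartheta\in(1/2,1)$ we take $\alpha_N$ with $\Phi_{n_0}=\vartheta$. This is possible by (i), (ii) and the intermediate value theorem.
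\end{itemize}
By \eqref{action} the levels $n\ge k$ of all these solutions have, uniformly on $[0,T]$, a squared $\cH^s$-norm
\begin{equation}\label{tail}
\lesssim\sum_{n\ge k}\lambda_n^{2s-2}E_n\approx\sum_{n\ge k}\gamma_n\lambda_n^{2s-3}.
\end{equation}
For $s<3/2$ this tends to zero as $k\to\infty$. We fix a subsequence of $N$ along which $\alpha_n^N$ converges for every $n$. Then the data converge in each $\cH^s$, $s<3/2$, to a limit $(u_0,u_1)$ which is the same in all cases. By \eqref{tail} with $k=n_0$ it lies in the given neighbourhood if $n_0$ is large.

Consider any one of our sequences of solutions. The functions $\sigma$ are bounded and equicontinuous by \eqref{apriori}. So they converge uniformly along a further subsequence. The background and each fixed level solve a linear ordinary differential equation with coefficient $m(\sigma)$, and hence converge as well. By \eqref{tail} the solutions converge in $C([0,T];\cH^s)$ for all $s<3/2$. The limit solves \eqref{K} with data $(u_0,u_1)$.

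The number $\Phi_n$ is a continuous function of $\alpha_n$ and of $\sigma\in C[0,T_n]$. So the relations in (i)--(iii) hold for the limits. Different values of $\vartheta$ thus give different solutions. The limits from (i) and (ii) differ on $[0,T_n]$ for every $n$, and $T_n\to0$.
\end{proof}

\begin{cor}
Let $A$ be one of the operators in Example~\ref{ex4}, let $m$ be smooth and non-constant with $\inf m>0$, and let $1\le s<3/2$. Then local uniqueness for \eqref{K} fails in $C([0,T];\cH^s)$. If $m$ is real analytic, for instance $m(\sigma)=1+\sigma$, it fails for a dense set of data in $\cH^s$.
\end{cor}
\begin{proof}
Apply Example~\ref{ex2} and Theorem~\ref{thm1}. In the analytic case the band-limited data for which $\sigma_*=\|A^{1/2}u_0^*\|^2$ satisfies (2) are dense in $\cH^s$.
\end{proof}

In particular Kirchhoff's equation is not well-posed in the energy space or in $\cH^{5/4}$, even for small data.

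The second result shows that assumption (2) cannot be dropped. Its proof uses the local uniqueness theorem of Langer and Woracek \cite{LW} in the following form. {\em Let $H_1,H_2$ be the Hamiltonians of two $2\times2$ canonical systems on $[0,\infty)$ in the limit point case, and let $a>0$. If their Weyl coefficients at $z=\i k$ differ by $O(e^{-2ak})$ as $k\to+\infty$, then $H_1$ and $H_2$ agree up to reparametrisation on the initial intervals where $\int_0^t(\det H_j)^{1/2}\d t<a$.}

\begin{thm}\label{thm2}
Let $A\ge0$ be any self-adjoint operator, and let $m=h^{-2}$ with $h(\sigma)=h_0+h_1\sigma$. For given data in $\cH^1$ there is at most one solution of \eqref{K} on $[0,T]$ with $h(\sigma(t))>0$ and constant energy.
\end{thm}

\begin{proof}
{\sl Part 1.} Let $u$ be such a solution and let $\mu(t)=m(\sigma(t))$, a positive continuous function. For $k>0$ put $F=k^2(k^2+A)^{-1}$, so that $FA=k^2(1-F)$, and define
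$$P=h_0+h_1\langle FAu,u\rangle,\qquad R=h_1\langle FAu,\dot u\rangle,\qquad K=h_1\langle FA\dot u,\dot u\rangle-k^2/h(\sigma).$$
Conservation of energy implies that $h_1\|\dot u\|^2-1/h(\sigma)$ is constant. So $K=\mathrm{const}-h_1k^2\langle F\dot u,\dot u\rangle$. From \eqref{K} we obtain
$$\dot P=2R,\qquad \dot R=K+k^2\mu P,\qquad \dot K=2k^2\mu R .$$
To justify the differentiation of the three scalar products, insert a bounded spectral projection, integrate in $t$ and remove the projection. It follows that $R^2-PK$ is independent of $t$. Up to normalisation and a multiple of the energy, this is the conserved generating function of \cite{CKV}.

The orbit is compact in $\cH^1$. Hence, as $k\to\infty$, we have $P\to h(\sigma)$, $R/k\to0$ and $K/k^2\to-1/h(\sigma)$ uniformly on $[0,T]$. For large $k$ the function
$$\chi=\frac{R-(R^2-PK)^{1/2}}P=-k\big(\mu^{1/2}+o(1)\big)$$
is therefore well defined. It solves $\dot\chi+\chi^2=k^2\mu$, and $\chi(0)$ is determined by the data.

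{\sl Part 2.} Extend $\mu$ by the constant $\mu(T)$ to $t>T$. Let $\phi$ be a positive decaying solution of $\ddot\phi=k^2\mu\phi$, and put $\chi_\infty=\dot\phi/\phi$. This function solves the same Riccati equation, with $\chi_\infty(T)=-k\mu(T)^{1/2}$. Integrating backwards we see that $\min\mu^{1/2}\le-\chi_\infty/k\le\max\mu^{1/2}$. From
$$\frac{\d}{\d t}(\chi-\chi_\infty)=-(\chi+\chi_\infty)(\chi-\chi_\infty)$$
we obtain $\chi_\infty(0)=\chi(0)+O(ke^{-2ak})$ with $2a=T\min\mu^{1/2}$.

The canonical system $\dot y_1=-zy_2$, $\dot y_2=z\mu y_1$ has the Hamiltonian $\operatorname{diag}(\mu,1)$. Its square integrable solution at $z=\i k$ is $(\phi,\i\dot\phi/k)$. So its Weyl coefficient is $\i\chi_\infty(0)/k$, up to a sign and an inversion that depend on conventions. This number is bounded and bounded away from zero.

For two solutions with the same data the Weyl coefficients are thus exponentially close. By \cite{LW} the Hamiltonians agree near $t=0$ up to reparametrisation. The reparametrisation is the identity, because both Hamiltonians have the entry $1$. Hence near $t=0$ the two solutions solve the same linear equation, and they coincide there, as one sees on bounded spectral subspaces. Restarting at the end of the maximal interval of coincidence shows that this interval is $[0,T]$.
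\end{proof}

\begin{rem}
Theorem~\ref{thm2} answers the uniqueness question of \cite{CKV} for energy conserving solutions. This class contains every limit of band-limited solutions in $C([0,T];\cH^1)$. We do not decide whether Pokhozhaev's equation also has solutions with non-constant energy. Nor do we address the existence of solutions of \eqref{K} for general $m$ and arbitrary data in $\cH^1$.
\end{rem}

\begin{appendix}
\section{Elementary computations}
1. We have $\log\lambda_n=n!+o(1)$ and $\log\gamma_n=2^n+O(1)$. So \eqref{scales} follows from $\log((n+1)!)=o(2^n)$, $2^{n+1}=o((n-1)!)$ and $n!=o((n+1)!)$. In the same way $e^{-\lambda_n}=o(\lambda_{n+2}^{-C})$ for every $C$. The errors in \eqref{scalar} for the levels $n$ and $n+1$ are therefore negligible.

2. The part of $u$ generated by $e_{n,j}$ is $U(t,B)e_{n,j}$, where $U(\cdot,\xi)$ solves \eqref{mode} with the initial values of $v_{n,j}$. Let $|\xi-\lambda_{n,j}|\le\exp(-\lambda_n^2)$, $t\le1$ and $\sigma\le\sigma_*+1$. Gronwall's inequality gives
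$$|U-v_{n,j}|+|\partial_tU-\dot v_{n,j}|\lesssim\exp(C\lambda_n-\lambda_n^2).$$
This proves \eqref{scalar}. It also shows that $\cN_n\le2E_n$ implies the bound $O(\lambda_n^{2s-2}E_n)$ for the squared $\cH^s$-norm of level $n$.

3. We have $G=-\frac12\partial_\sigma(M^{-1/2})$. At $J=V=0$ this gives $G_J=\frac14(h^3M_J)'$ and $G_V=\frac14(h^3M_V)'$. By \eqref{M},
$$h^3M_J=-hh',\qquad h^3M_V=-(h^2h''-hh'^2).$$
Consequently
$$-4(h'G_J+G_V)=h'(hh')'+(h^2h''-hh'^2)'=hh'h''+h^2h'''=h\,(hh'')' .$$
\end{appendix}

\end{document}
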